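\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Dip}{\mathrm{Dip}}
\newcommand{\Gain}{\mathrm{Gain}}
\newcommand{\Cheap}{\mathrm{Cheap}}
\newcommand{\Road}{\mathrm{Road}}
\newcommand{\Relay}{\mathrm{Relay}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\title[Coexistence in the Kordzakhia--Lalley model]{Coexistence in the planar Kordzakhia--Lalley competition model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the competition model of Kordzakhia and Lalley on $\Z^2$, in which species of equal strength colonize the vacant sites and also take sites from one another.
We prove that, for any number of species and any finite initial configuration in which they are all present, there is a positive probability that they all survive, each of them holding a cone.
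Mutual survival was known for two species under the unproved assumption that the asymptotic shape of Richardson's model is uniformly curved.
We replace this assumption by a logarithmic modulus of continuity for the normal to the shape, which we establish by a telescoping argument.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{KL}, Kordzakhia and Lalley introduced a competition model on $\Z^d$ in which no site is won once and for all. Each site is vacant or carries a color, and each occupied site imposes its color on each of its neighbors at rate $1$, whether this neighbor is vacant or not. The occupied set thus grows as in Richardson's model~\cite{Richardson}, while the colors inside it evolve as in the voter model. When the process starts from finitely many sites of two colors, there are two possible outcomes:
\begin{itemize}
\item one of the colors disappears after a finite time,
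\item or both are present at all times, which is called \textit{mutual survival}, or \textit{coexistence}.
\end{itemize}
The question is whether the second outcome has positive probability. Kordzakhia and Lalley showed that it has, provided that the asymptotic shape of Richardson's model is uniformly curved. As far as we know, this assumption has been neither verified nor removed in any dimension $d\ge2$.

When occupied sites keep their color, one recovers the two-type Richardson model, which is much better understood. For equal rates, coexistence was proved in the plane by H\"aggstr\"om and Pemantle~\cite{HP}, and in every dimension by Garet and Marchand~\cite{GM} and by Hoffman~\cite{Hoffman}. For unequal rates, it has recently been ruled out in the plane by Amir, Elboim and Kozma~\cite{AEK}. The proofs for equal rates need no curvature, but they use the fact that the color of a site is decided by comparing two travel times. This is lost in the model of Kordzakhia and Lalley.

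The purpose of this paper is to settle the question in the plane. We prove, with no assumption on the shape, that \textit{any finite number of species coexist with positive probability on $\Z^2$, from any finite configuration in which they are all present}. Moreover, each of them can keep a whole cone, and therefore a positive fraction of the occupied sites (Theorem~\ref{main}). The case $d\ge3$ remains open.

The proof goes as follows. As in~\cite{KL}, the color of a site is read on its ancestral line, which is almost a geodesic for the asymptotic norm. This keeps the ancestral line in a given direction when the time goes down from $t$ to a power of $t$, but infinitely many such steps are needed. The danger comes from the corners of the shape, through which the line could slip from one side to the next. The key step, in Section~3, is to show that approximate corners flatten at a logarithmic rate (Theorem~\ref{smooth}).

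This step bears some resemblance to the argument of Garet and Marchand~\cite{GM}. They write a long travel time as a telescoping sum of increments, whose average is imposed by the asymptotic speed. They add the sums obtained in two opposite directions, and show that the absence of coexistence would give the increments a one-sided bound incompatible with this average. Our argument concerns the corners rather than the colors. It involves the two opposite lateral deviations from a given direction, and the increments are the excesses of the travel time over a linear form.

A recent preprint of OpenAI~\cite{OpenAI} states that the planar shape is strictly convex with a $C^1$ boundary, and Janjigian, Rassoul-Agha and Sepp\"al\"ainen~\cite{JRS} have adapted and sharpened its argument for the corner growth model. Differentiability itself is therefore not new. The announced statement is qualitative, whereas we need a rate in order to sum our errors. We do not use these works. We have not compared their proofs with ours, and the methods may overlap.

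In Section~4, we deduce that the normal to the shape is almost constant along every ancestral line. In Section~5, a modification of the beginning of the process, in the spirit of the finite energy arguments of~\cite{GM}, gives the result for every initial configuration.

We first recall the construction of the model and the estimates that we need.

\section{Reminder on the model and on the asymptotic shape results}

The Euclidean norm is denoted by $|\cdot|$. The letters $C$ and $c$ stand for positive constants whose values may change from line to line.

\subsection*{Construction of the competition model}
To each ordered pair $(a,b)$ of neighbors in $\Z^2$, attach an independent Poisson process of rate $1$, whose points are called \textit{arrows} from $a$ to $b$. Each site is vacant or has a color in $\{1,\dots,K\}$, and finitely many sites are initially occupied. At an arrow from $a$ to $b$, the site $b$ takes the color of $a$ if $a$ is occupied, and nothing happens otherwise. We write $Z_t$ for the set of occupied sites at time $t$.

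For $r\le t$, let $Z^{a,r}_t$ be the set of sites that can be reached from $a$ by following arrows at increasing times in $(r,t]$. It is connected, contains $a$ and grows with $t$. Moreover, $Z_t=\bigcup_{a\in Z_r}Z^{a,r}_t$.

\subsection*{Ancestral lines}
Let $z\in Z_t$. Start from $z$ at time $t$ and go backwards in time. On meeting an arrow that points to the current site and whose tail was occupied just before, jump to this tail. The position $\xi_r$ at time $r$ defines the \textit{ancestral line} of $(z,t)$. The site $\xi_r$ is occupied at time $r$, it then has the color that $z$ has at time $t$, and
\begin{equation}\label{directed}
\xi_{r'}\in Z^{\xi_r,r}_{r'}\qquad\text{for }r\le r'\le t.
\end{equation}
If one jumps along every arrow that points to the current site, one gets the \textit{free walk} from $(z,t)$. It is a simple random walk with jump rate $4$.

\subsection*{The travel time}
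Give the edges of $\Z^2$ independent exponential passage times of mean $1$. Let $T(\gamma)$ be the sum of the passage times along a path $\gamma$, and $T(a,b)$ its infimum over the paths from $a$ to $b$. This infimum is almost surely attained by a self-avoiding path, called a geodesic. By the lack of memory of the exponential law, $Z^{a,r}_t$ has the law of $\{b:\ T(a,b)\le t-r\}$.

There is a norm $\mu$ on $\R^2$, invariant under the symmetries of the lattice, such that $T(0,nz)/n\to\mu(z)$ almost surely for $z\in\Z^2$; see~\cite{Kesten86}. Its unit ball is the asymptotic shape. We set
$$\Lambda(r)=\{z\in\Z^2:\ \mu(z)\le r\}.$$

\subsection*{Moderate deviations}
Kesten~\cite{Kesten93} proved that
$$\P\big(|T(0,z)-\E T(0,z)|\ge\lambda|z|^{1/2}\big)\le Ce^{-c\lambda}\qquad\text{for }\lambda\le c|z|,$$
and Alexander~\cite[Theorem~3.2]{Alexander} that $0\le\E T(0,z)-\mu(z)\le C|z|^{1/2}\log|z|$ for large $|z|$. We only need the following consequence.

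\begin{lemma}\label{moderate}
For each $A>0$, there exist $C,c>0$ such that, for $r\ge1$ and $z\in\Z^2$ with $|z|\le Ar$,
$$\P\big(|T(0,z)-\mu(z)|>r^{3/5}\big)\le C\exp(-r^c).$$
\end{lemma}

\begin{proof}
If $|z|\ge r^{1/2}$, use the two previous results with $\lambda=r^{1/20}$. Otherwise $\mu(z)\le Cr^{1/2}$, and $T(0,z)$ is bounded by a sum of at most $2r^{1/2}$ independent exponential variables.
\end{proof}

\subsection*{Disjoint occurrence}
Consider events $A_1,\dots,A_k$, each of the form ``one among finitely many given paths $\gamma$ satisfies $T(\gamma)\le t_\gamma$''. By the inequality of van den Berg and Kesten~\cite{BK} (see~\cite{AGH} for continuous variables), the probability that they are realized by pairwise edge-disjoint paths is at most $\prod_i\P(A_i)$.

\section{Regularity result for the asymptotic shape}

Let $v\in\R^2$ satisfy $\mu(v)=1$, and let $u$ be a Euclidean unit vector orthogonal to $v$. For $s>0$, set
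$$\theta_v(s)=\frac{\mu(v+su)+\mu(v-su)-2}{2s}.$$
By convexity, $\theta_v$ is non-decreasing and $0\le\theta_v\le\mu(u)$. It measures the angle of the shape at $v$, as seen at scale $s$.

\begin{theorem}\label{smooth}
There exist $C,\alpha>0$ such that $\theta_v(s)\le C(\log(1/s))^{-\alpha}$ for every $v$ with $\mu(v)=1$ and every $s\in(0,3/4]$.
\end{theorem}

We identify linear forms with vectors.

\begin{coro}\label{normal}
The norm $\mu$ has a continuous gradient $\nu$ on $\R^2\setminus\{0\}$. Let $z\ne0$ and $\beta\in(0,1/2]$. If a linear form $\rho\le\mu$ satisfies $\rho(z)\ge(1-\beta)\mu(z)$, then
$$|\rho-\nu(z)|\le C(\log(1/\beta))^{-\alpha}.$$
\end{coro}

\begin{proof}
Let $v=z/\mu(z)$. The convex function $\mu$ has a derivative at $v$ in the direction $u$ because $\theta_v(0+)=0$, and in the direction $v$ by homogeneity. It is therefore differentiable away from $0$, and its gradient is continuous by convexity. For $t=\pm\sqrt\beta$, we have $\mu(v-tu)\ge1-t\,\nu(z)\cdot u$, so
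$$1-\beta+t\rho(u)\le\mu(v+tu)\le1+t\,\nu(z)\cdot u+2|t|\theta_v(|t|).$$
Thus $|(\rho-\nu(z))\cdot u|\le\sqrt\beta+2\theta_v(\sqrt\beta)$. We also have $|(\rho-\nu(z))\cdot v|\le\beta$.
\end{proof}

Theorem~\ref{smooth} will follow from a contraction property.

\begin{lemma}\label{contraction}
There exist $\epsilon,s_0\in(0,1)$ such that, for every $v$ and every $s\le s_0$,
$$\theta_v(s^{40})\le\max\Big\{s,\ \frac{\theta_v(s)}{1+\epsilon}\Big\}.$$
\end{lemma}

Let us first describe the idea. If the angle hardly changes between the scales $s$ and $s^{40}$, then a lateral move has an almost linear price. A path that drifts to one side can then choose among many parallel lanes at almost no extra cost. If a lane offered a gain with a fixed probability, this gain could be collected again and again, which the asymptotic speed in the direction of the drift forbids. On the other hand, the increments of a long geodesic in the direction $v$ have zero average excess, and this forces such gains to exist on one side or the other.

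\subsection*{Framework}
Until the proof of Lemma~\ref{contraction} is complete, we fix $v$ and $s$, we put $\delta=s^{40}$ and $\theta=\theta_v(\delta)$, and we assume that
\begin{equation}\label{corner}
\theta>s\qquad\text{and}\qquad\theta_v(s)\le(1+\epsilon)\theta.
\end{equation}
We will reach a contradiction for a suitable $\epsilon$ and all small $s$. The constants, the meaning of ``$s$ small'' and the terms $o(1)$, which refer to $s\to0$, are uniform in $v$.

Write $z=x(z)v+y(z)u$, and define a linear form $\rho$ by
$$\rho(v)=1,\qquad\rho(u)=\frac{\mu(v+\delta u)-\mu(v-\delta u)}{2\delta}.$$
Note that $|\rho(u)|\le\mu(u)$, so that crossing an edge changes $x$, $y$ and $\rho$ by at most $C$.

The function $F(t)=(\mu-\rho)(v+tu)$ is convex, with $F(0)=0$ and $F(\pm\delta)=\theta\delta$. Hence $F(t)\ge\theta|t|$ for $|t|\ge\delta$, and $F(t)\ge-\theta|t|$ for $|t|\le\delta$. Since $F(s)+F(-s)\le2(1+\epsilon)\theta s$, we also get $F(\pm s)\le(1+2\epsilon)\theta s$. By convexity and homogeneity,
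\begin{align}
\mu(z)-\rho(z)&\ge\theta|y(z)|-2\theta\delta|x(z)|&&\text{for every }z,\label{lower}\\
\mu(z)-\rho(z)&\le(1+2\epsilon)\theta|y(z)|&&\text{if }|y(z)|\le s\,x(z).\label{upper}
\end{align}
For $x(z)<0$, inequality (\ref{lower}) follows from the case $x=0$ and from $\mu(z)\ge\mu(y(z)u)-|x(z)|$.

We use the scales
$$W=s^{-10},\qquad\ell=W^{13/10},\qquad n_*=\max\{2^j\ell:\ j\in\Z,\ 2^j\ell\le W^4\}.$$
Thus $\delta=W^{-4}$ and $W^{9/10}\le\theta W\le CW$. By Lemma~\ref{moderate}, the following event has probability $1-o(1)$:
$$\Omega_0=\big\{|T(a,b)-\mu(b-a)|\le\max(|b-a|,W)^{3/5}\text{ whenever }|a|,|b|\le W^{15}\big\}.$$

For a path $\gamma$ from $a$ to $b$ and a sign $\sigma=\pm1$, define
$$h(\gamma)=\frac{y(b-a)}W,\qquad X(\gamma)=\frac{T(\gamma)-\rho(b-a)}{\theta W},\qquad X_\sigma(\gamma)=X(\gamma)-\sigma h(\gamma).$$
We call $X(\gamma)$ the \textit{excess} of $\gamma$. These three quantities are additive under concatenation.

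A self-avoiding path, possibly reduced to one site, is \textit{narrow} if any two of its sites differ by at most $3W$ in the coordinate $y$ and by at most $3n_*$ in the coordinate $x$. Set
$$R(n)=\{z:\ |x(z)|\le n,\ |y(z)|\le W\},\qquad\eta=1/20,$$
and consider the following events.
\begin{itemize}
\item $\Gain_\sigma$: some narrow path starting in $R(\ell)$ has $X_\sigma\le-\eta$.
\item $\Dip_\sigma(n)$: some narrow path starting in $R(n)$ has $X_\sigma\le-1/4$. We also put $\Dip(n)=\Dip_+(n)\cup\Dip_-(n)$.
\item $\Cheap(n)$: some narrow path from $R(\ell)$ to $\{|x-n|\le\ell\}$ has $X\le\eta$.
\item $\Road_\sigma(n)$: some narrow path from $R(\ell)$ to $\{|x-n|\le\ell\}$ has $X_\sigma\le4\eta$ on each of its initial segments.
\item $\Relay_\sigma$: there are a narrow path $\gamma_1$ from $R(\ell)$ to a site $b$, and a narrow path $\gamma_2$ starting at a site $a$, such that
$$\ell\le x(a-b)\le5\ell,\qquad8W\le\sigma y(a)\le12W,\qquad X_\sigma(\gamma_1)+X_\sigma(\gamma_2)\le-\eta.$$
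\end{itemize}
The translate of an event by a vector of $\R^2$ means its translate by a closest vector of $\Z^2$. This preserves probabilities, and the rounding changes the coordinates by at most $C$.

The next two lemmas are the telescoping arguments. The first one says that the increments cannot be made too small.

\begin{lemma}\label{nogain}
Let $p\in(0,1)$ and $\epsilon\le\eta p/500$. For small $s$, we have $\P(\Relay_\sigma)<p$ for both signs $\sigma$.
\end{lemma}

\begin{proof}
Changing $u$ into $-u$ if necessary, suppose that $\P(\Relay_+)\ge p$. This event only depends on the edges in the strip $\{|y|\le15W\}$.

Let $N=\lceil W^{10}\rceil$. We build sites $a_0=0,a_1,\dots,a_N$. Given $a_i$, examine the translates of $\Relay_+$ by
$$a_i+3\ell v+40jWu,\qquad j=1,2,\dots,$$
and let $J_i$ be the first $j$ for which the event occurs. Choose two paths $\gamma_1^i,\gamma_2^i$ that realize it, by a fixed rule using only the edges of the corresponding strip. Let $a_{i+1}$ be the end of $\gamma_2^i$.

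This site lies at least $5W$ above the axis of the last strip examined, so all the strips examined during the construction are disjoint. The $J_i$ are therefore independent geometric variables with a common parameter at least $p$. With probability $1-o(1)$, the event $\Omega_0$ occurs and
$$\sum_{i<N}J_i\le2N/p,\qquad\max_{i<N}J_i\le W^{1/10}.$$
Fix such a configuration. Then $|x(a_{i+1}-a_i)|\le7n_*$, and all the sites that we use are at distance at most $CW^{14}$ from the origin.

Join $a_i$ to the start of $\gamma_1^i$, and the end of $\gamma_1^i$ to the start of $\gamma_2^i$, by geodesics, which we call \textit{links}. The displacement $z$ of a link satisfies $\ell\le x(z)\le5\ell$. We have $0\le h\le42J_i$ for the first link and $0\le h\le16$ for the second, so $0\le y(z)\le s\,x(z)$ for small $s$. By (\ref{upper}) and the definition of $\Omega_0$, each link satisfies
$$X_+\le2\epsilon h+\frac{C\ell^{3/5}}{\theta W}=2\epsilon h+o(1).$$
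Let $\Gamma$ be the concatenation of all these paths, which goes from $0$ to $a_N$. Summing the increments gives
$$X_+(\Gamma)\le-\eta N+116\,\epsilon\sum_{i<N}J_i+o(N)\le-\frac\eta2N+o(N).$$
But $T(\Gamma)\ge T(0,a_N)$, so (\ref{lower}) and $\Omega_0$ give
$$X_+(\Gamma)\ge-\frac{14\delta Nn_*}W-\frac{(CW^{14})^{3/5}}{\theta W}\ge-\frac{14N}W-CW^{15/2}=-o(N).$$
This is a contradiction for small $s$.
\end{proof}

The second lemma says that the increments cannot all be large. The counting of skeletons in its proof is classical; see~\cite{Kesten86,Alexander}. Define $p_0$ by $30(2p_0)^{\eta/4}=1/2$.

\begin{lemma}\label{noloss}
For small $s$ and every $n\in[16\ell,n_*]$,
$$\max\{\P(\Dip(n)),\ \P(\Cheap(n))\}\ge p_0.$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be a geodesic from $0$ to a site closest to $W^{14}v$. As $\mu(v)=\rho(v)$, we have on $\Omega_0$
\begin{equation}\label{total}
X(\Gamma)\le CW^{15/2}.
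\end{equation}

We cut $\Gamma$ into successive pieces. Suppose that a piece starts at $a$, and let $j$ and $i$ be integers closest to $x(a)/n$ and $y(a)/W$. The piece stops at the first site where one of the following holds, $h$ and $X$ being counted from $a$:
$$x\ge(j+1)n,\qquad x\le(j-1)n,\qquad|h|\ge1,\qquad X\le-1.$$
This gives $M$ narrow pieces, with $M\ge W^{10}/3$, and a remainder whose excess is larger than $-1$. An edge lowers $X$ by at most $C/(\theta W)$, so every piece has $X\ge-2$.

Call a piece \textit{forward} if the first stopping condition holds at its end. A forward piece is \textit{full} if it is the first piece or follows a forward piece. It then starts within $C$ of the line $x=jn$ and ends within $C$ of the line $x=(j+1)n$. Finally, call a piece \textit{exceptional} if $X\le|h|-1/4$, or if it is full and $X\le\eta$.

A piece that is not exceptional satisfies the following bounds.
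\begin{itemize}
\item If it is full, then $X\ge\eta$.
\item If it is forward but not full, then $X\ge-1/4$.
\item If it is not forward, then $X\ge3/4$. Indeed, it cannot have $X\le-1$. If $|h|\ge1$, the bound comes from the definition. If it ends with $x\le(j-1)n$, then $X\ge(n/2-CW)/(\theta W)\ge1$.
\end{itemize}
Each piece of the second kind follows a piece of the third kind. So these lower bounds, summed over all the pieces, give at least $\eta M$. An exceptional piece misses its bound by at most $3$. If $M'$ is the number of exceptional pieces, we obtain
$$X(\Gamma)\ge\eta M-3M'-1.$$
With (\ref{total}), this shows that $M'\ge\eta M/4$ on $\Omega_0$.

An exceptional piece with indices $(j,i)$ realizes the translate of $\Dip(n)\cup\Cheap(n)$ by $jnv+iWu$, and the pieces are edge-disjoint. From one piece to the next, $j$ changes by at most $1$ and $i$ by at most $2$. There are thus at most $15^M$ sequences of indices, and at most $2^M$ choices for the set of exceptional pieces. If the lemma were false, the inequality of van den Berg and Kesten would give
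$$\P(\Omega_0)\le\sum_{M\ge W^{10}/3}30^M(2p_0)^{\eta M/4}=o(1),$$
whereas $\P(\Omega_0)=1-o(1)$.
\end{proof}

It remains to compare the events. Point (iv) below uses a small change of measure in a thin region, a device familiar from planar fluctuation bounds; see~\cite{NP,DEP}.

\begin{lemma}\label{compare}
Let $q=\max_\sigma\P(\Relay_\sigma)$. There is a constant $C_0\ge1$ such that, for small $s$, for $n\in[16\ell,n_*]$ and for both signs $\sigma$:
\begin{itemize}
\item[(i)] $\P(\Gain_\sigma)\le q$ and $\P(\Dip(16\ell))\le68q$;
\item[(ii)] $\P(\Road_\sigma(n))\ge\P(\Cheap(n))-12q$;
\item[(iii)] $\P(\Road_\sigma(n))\,\P(\Dip_\sigma(n/4))\le q$;
\item[(iv)] $\P(\Cheap(n_*))\le C_0\sqrt q$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The translate of $\Gain_\sigma$ by $3\ell v+10\sigma Wu$ implies $\Relay_\sigma$, with $\gamma_1$ reduced to the origin. For the second bound, cover $R(16\ell)$ by $34$ lattice translates of $R(\ell)$ and use $\eta\le1/4$.

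(ii) Let $G$ be the event that some narrow path \textit{ending} in $\{|x-n|\le\ell,\ |y|\le4W\}$ has $X_\sigma\le-\eta$. Applying $z\mapsto-z$ to a path and then reversing it preserves its displacement, and this symmetry preserves the law of the passage times. Since the above rectangle is covered by $10$ lattice translates of $R(\ell)$, we get $\P(G)\le10q$.

Suppose that $\gamma$ realizes $\Cheap(n)$ and that none of $\Gain_+$, $\Gain_-$ and $G$ occurs. Then $|h(\gamma)|\le X(\gamma)+\eta\le2\eta$, so $X_\sigma(\gamma)\le3\eta$. Every final segment of $\gamma$ has $X_\sigma>-\eta$. Hence every initial segment has $X_\sigma\le4\eta$.

(iii) The event $\Road_\sigma(n)$ depends on the edges in $\{|y|\le4W\}$. The translate of $\Dip_\sigma(n/4)$ by $(n/2)v+10\sigma Wu$ depends on the edges in $\{\sigma y\ge5W\}$, so the two events are independent. Suppose that both occur, and let $\gamma_2$ realize the second one. Its starting site $a$ satisfies $\ell\le x(a)-2\ell\le n-\ell$. The path realizing $\Road_\sigma(n)$ thus visits a site $b$ with $|x(a-b)-2\ell|\le C$. Let $\gamma_1$ be its initial segment up to $b$. As $4\eta-1/4=-\eta$, the pair $(\gamma_1,\gamma_2)$ realizes $\Relay_\sigma$.

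(iv) Put $\kappa=(n_*W)^{-1/2}$. The events $\Cheap(n_*)$ and $\Gain_+$ only depend on the edges in $\{|x|\le4n_*,\ |y|\le4W\}$, and there are at most $C\kappa^{-2}$ such edges. Multiply their passage times by $1-\kappa$, and let $\P'$ be the resulting law.

The displacement $z$ of a path realizing $\Cheap(n_*)$ satisfies $\rho(z)\ge n_*/2$. After the multiplication, this path has
$$X_+\le\eta+3-\frac{\kappa n_*}{2\theta W}\le\eta+3-cW^{1/2}\le-\eta.$$
Hence $\P(\Cheap(n_*))\le\P'(\Gain_+)$. For a single edge, the second moment of the density of the new law with respect to the old one equals $(1-\kappa^2)^{-1}$. So $\E[(d\P'/d\P)^2]\le C$, and we conclude by the Cauchy--Schwarz inequality and (i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{contraction}]
Set $p=p_0^2/(100C_0^2)$ and $\epsilon=\eta p/500$. Suppose that the inequality of the lemma fails for some $v$ and some small $s$. Then (\ref{corner}) holds, and Lemma~\ref{nogain} gives $q<p$.

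By Lemma~\ref{compare}(i), $\P(\Dip(16\ell))<p_0$. By Lemma~\ref{compare}(iv), $\P(\Cheap(n_*))<p_0$, so Lemma~\ref{noloss} gives $\P(\Dip(n_*))\ge p_0$. There is therefore an $n=2^j\ell\in[16\ell,n_*/2]$ such that
$$\P(\Dip(n))<p_0\le\P(\Dip(2n)).$$
The first inequality and Lemma~\ref{noloss} give $\P(\Cheap(n))\ge p_0$. By Lemma~\ref{compare}(ii), $\P(\Road_\sigma(n))\ge p_0/2$ for both signs.

The rectangle $R(2n)$ is covered by $20$ lattice translates of $R(n/4)$. So the second inequality gives $\P(\Dip_\sigma(n/4))\ge p_0/40$ for at least one sign. Lemma~\ref{compare}(iii) now yields $q\ge p_0^2/80>p$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Let $s_j=s_0^{40^j}$. Lemma~\ref{contraction} gives by induction $\theta_v(s_j)\le C(1+\epsilon)^{-j}$. Since $\theta_v$ is monotone and bounded, the theorem follows with $\alpha=\log(1+\epsilon)/\log40$.
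\end{proof}

\section{Stability of the normal along ancestral lines}

We now return to the competition model. It is convenient to start it at a large integer time $m$, from an occupied set close to $\Lambda(m)$. The colors play no role in this section.

\begin{theorem}\label{stable}
There exist $C,c>0$ such that the following holds for every large integer $m$. Start the process at time $m$ from a configuration with
$$\Lambda(m)\subset Z_m\subset\Lambda(m+m^{1/2}).$$
Then, with probability at least $1-C\exp(-m^c)$, for every $t\ge m$ and every $z\in Z_t$ with $\mu(z)\ge t^{2/3}$, the ancestral line of $(z,t)$ satisfies
$$\mu(\xi_m)\ge\frac{m^{2/3}}2\qquad\text{and}\qquad|\nu(\xi_m)-\nu(z)|\le\frac C{(\log m)^\alpha}.$$
\end{theorem}

The picture is that of Kordzakhia and Lalley~\cite{KL}, and is close to Newman's treatment of geodesics~\cite{Newman}. Going backwards in time, an ancestral line hardly moves until the boundary of the occupied set reaches it. It must then travel at full speed towards the origin. We follow its normal rather than its direction, and we pass from time $t$ to time $t^{2/3}$ in a single step, so that a logarithmic modulus is enough.

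\begin{proof}
Let $\Omega_m$ be the event that, for all integers $m\le r\le k$ and all $a\in\Lambda(2k)$,
\begin{equation}\label{balls}
a+\Lambda(k-r-k^{3/5})\subset Z^{a,r}_k\subset a+\Lambda(k-r+k^{3/5}),
\end{equation}
and the free walk from $(a,k)$ stays in $a+\Lambda(k^{3/5})$ down to time $m$.

Since $Z^{a,r}_k$ is connected, (\ref{balls}) can be checked on the sites at distance at most $Ck$ from $a$. Lemma~\ref{moderate}, the usual exponential bound for the simple random walk and a union bound give $\P(\Omega_m)\ge1-C\exp(-m^c)$. We work on $\Omega_m$ from now on.

For every integer $k\ge m$, we have
\begin{equation}\label{occupied}
\Lambda(k-2k^{3/5})\subset Z_k\subset\Lambda(k+2k^{3/5}).
\end{equation}
This follows from (\ref{balls}) with $r=m$. For the first inclusion, note that if $\mu(z)>m$, there is $a\in\Lambda(m)$ with $\mu(z-a)\le\mu(z)-m+C$.

Let $t>m$ and $z\in Z_t$ with $\mu(z)\ge t^{2/3}$. Put
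$$\Delta=t^{3/5},\qquad r=\max(m,\lceil t^{2/3}\rceil),\qquad a=\xi_r.$$
We first prove that
\begin{equation}\label{step}
\mu(z-a)\le(\mu(z)-r)_++12\Delta.
\end{equation}

Let $k=\lfloor t\rfloor$. By (\ref{directed}), $z\in Z^{\xi_k,k}_{k+1}$, so $\mu(z-\xi_k)\le2\Delta$. The free walk from $(\xi_k,k)$ therefore stays within $\mu$-distance $3\Delta$ of $z$, and all the neighbors of the sites that it visits belong to $\Lambda(\mu(z)+4\Delta)$. Set
$$k'=\min\big(k,\ \lceil\max(\mu(z),r)+7\Delta\rceil\big),$$
so that $r\le k'\le k$. If $k'<k$, then (\ref{occupied}) shows that $\Lambda(\mu(z)+4\Delta)$ is fully occupied from time $k'$ on. The ancestral line then coincides with the free walk on $[k',k]$. In both cases, $\mu(z-\xi_{k'})\le3\Delta$. Finally, (\ref{directed}) and (\ref{balls}) give
$$\mu(\xi_{k'}-a)\le k'-r+\Delta\le(\mu(z)-r)_++9\Delta,$$
which proves (\ref{step}).

Now let $L=\min(\mu(z),r)$, which is at least $t^{2/3}$. We have $\nu(z)\le\mu$ and $\nu(z)\cdot z=\mu(z)$, so (\ref{step}) gives
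$$\nu(z)\cdot a\ge\mu(z)-\mu(z-a)\ge L-12\Delta.$$
We also have $\mu(a)\le L+12\Delta$: use (\ref{occupied}) if $L=r$, and (\ref{step}) if $L=\mu(z)$. For large $m$, it follows that
$$\mu(a)\ge\frac{t^{2/3}}2\qquad\text{and}\qquad\nu(z)\cdot a\ge(1-48t^{-1/15})\mu(a).$$
By Corollary~\ref{normal}, $|\nu(a)-\nu(z)|\le C(\log t)^{-\alpha}$.

If $r>m$, then $\mu(a)\ge r^{2/3}$, and we can repeat the argument from $(a,r)$. We obtain times $t=t_0>t_1>\dots>t_j=m$, with $\log t_{i+1}\le\frac34\log t_i$ except possibly at the last step. Thus
$$|\nu(\xi_m)-\nu(z)|\le C\sum_{i<j}(\log t_i)^{-\alpha}\le C(\log m)^{-\alpha}.$$
The last step also gives $\mu(\xi_m)\ge m^{2/3}/2$.
\end{proof}

\section{Mutual survival for any number of species}

The normal $\nu$ is continuous on the unit circle and satisfies $\nu(-z)=-\nu(z)\ne0$. It therefore takes infinitely many values, and vectors as in the next statement exist for every $K$.

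\begin{theorem}\label{main}
Consider the competition model on $\Z^2$, started from any finite configuration in which each of the colors $1,\dots,K$ is present. Let $v_1,\dots,v_K$ be non-zero vectors whose normals $\nu(v_i)$ are distinct. There exist open cones $\mathcal C_i\ni v_i$ such that, with positive probability, the following holds for every $i$:
\begin{enumerate}
\item for all large $t$, every site $z\in Z_t\cap\mathcal C_i$ with $\mu(z)\ge t^{2/3}$ has color $i$ at time $t$;
\item the proportion of sites of color $i$ in $Z_t$ has a positive lower limit.
\end{enumerate}
In particular, the $K$ species coexist with positive probability.
\end{theorem}

\subsection*{Examples}
1. Start from one red site and one blue site, at arbitrary positions. Then both colors survive with positive probability. This is the planar case of the theorem of~\cite{KL}, without its curvature assumption.

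2. Start from $\Lambda(m)$, with the sites of positive first coordinate red and the others blue. Let $e_1=(1,0)$. By symmetry, $\nu(e_1)=\mu(e_1)e_1$. Since $\nu(a)\cdot a=\mu(a)$, a site $a\ne0$ whose normal is close to $\pm\nu(e_1)$ has a first coordinate of sign $\pm$. Theorem~\ref{stable} and (\ref{occupied}) then show that coexistence has probability at least $1-C\exp(-m^c)$.

\subsection*{Remarks}
1. No color needs an initial access to infinity, since a species can make its way through the others.

2. If one grants the strict convexity stated in~\cite{OpenAI}, distinct directions have distinct normals. Any $K$ distinct directions can then be prescribed in Theorem~\ref{main}.

3. We do not prove that the colored regions have an asymptotic shape. Nor do we treat $d\ge3$, where a geodesic could wander along an edge of the shape, which the argument of Section~3 does not control.

\begin{proof}[Proof of Theorem~\ref{main}]
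The set $\{z\ne0:\ \nu(z)=\nu(v_i)\}$ is the convex cone $\{\mu(z)=\nu(v_i)\cdot z\}$ without its apex. These $K$ sets are disjoint. We can thus choose closed angular sectors $S_1,\dots,S_K$, meeting only at the origin, that contain them in their interiors. By compactness, there is $\beta>0$ such that
$$|\nu(z)-\nu(v_i)|\le2\beta\quad\Longrightarrow\quad z\in S_i.$$
Set $\mathcal C_i=\{z\ne0:\ |\nu(z)-\nu(v_i)|<\beta\}$.

For a large integer $m$, let $V_i$ be the set of corners of the closed unit lattice squares that meet $S_i\cap\{m^{2/3}/2\le\mu\le m\}$. It is a connected subset of $\Lambda(m+m^{1/2})$, and it meets neither $V_j$ nor $S_j$ for $j\ne i$. The set $\Lambda(m)$ is also connected, because $\mu$ is non-decreasing in the absolute value of each coordinate.

We claim that, with positive probability,
\begin{equation}\label{target}
Z_m=\Lambda(m)\cup\bigcup_iV_i\quad\text{and each }V_i\text{ has color }i\text{ at time }m.
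\end{equation}
Mark one site of each color in the initial configuration. An arrow from a marked site to an unmarked neighbor copies the color, and we move the mark along with it. We use the following finite sequence of arrows.
\begin{itemize}
\item Take the marks by decreasing first coordinate. Push them to the right along their rows, to fixed columns spaced $10$ apart, the first mark going furthest. No mark meets another one.
\item Move the marks one after the other inside $\Lambda(m)$, bringing mark $i$ to a site of $V_i$ close to $mv_i/(2\mu(v_i))$. For large $m$, the other marks are isolated and far from the boundary of $\Lambda(m)$, so they can be bypassed.
\item Spread color $i$ from its mark along a spanning tree of $V_i$.
\item Fill the vacant sites of $\Lambda(m)$ one by one, each from an occupied neighbor.
\end{itemize}
With positive probability, these arrows occur in this order during $[0,m]$, and no other arrow leaves a site of $\Lambda(m+m^{1/2})$ during this time. This proves the claim.

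Take $m$ so large that the probability in Theorem~\ref{stable} is positive and that the error on the normals is smaller than $\beta$. The event $\Omega_m$ from its proof only depends on the arrows after time $m$. So, with positive probability, both (\ref{target}) and $\Omega_m$ occur.

On this event, let $t\ge m$ and $z\in Z_t\cap\mathcal C_i$ with $\mu(z)\ge t^{2/3}$. The ancestor $\xi_m$ of $(z,t)$ belongs to $Z_m\cap S_i$ and satisfies $\mu(\xi_m)\ge m^{2/3}/2$. It thus belongs to $V_i$, and $z$ has color $i$ at time $t$. This is the first point. The second point follows from the first one and from (\ref{occupied}), since $\mathcal C_i$ is a non-empty open cone.
\end{proof}

\end{document}
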